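\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\D{\mathbb D}
\newcommand\cO{{\mathcal O}_C}
\newcommand\cM{\mathcal M}
\newcommand\cD{\mathcal D}
\newcommand\T{{\mathcal T}_C}
\newcommand\rk{\operatorname{rk}}
\newcommand\gap{\operatorname{gap}}
\newcommand\GL{\widetilde{\mathrm{GL}}^{+}(2,\R)}
\renewcommand\labelenumi{\textup{(\alph{enumi})}}

\begin{document}

\title[A logarithmic Clifford theorem]{A logarithmic Clifford theorem and the Brill--Noether function of a very general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of large genus $g$. We prove that, for a semistable bundle of any rank $r$ on $C$, the logarithmic mean of $h^0$ and $h^1$ is at most $r(g-1)/(\log g-3)$. Hence the Brill--Noether function of $C$, which governs stability conditions on coherent systems, lies within $O(g/\log g)$ of the Riemann--Roch lower bound. We also show, uniformly in the rank, that the maximal number of sections predicted by the Brill--Noether count is correct up to a constant factor for slopes up to $(\frac12-\delta)g$, and is asymptotically exact for slopes up to $g^{o(1)}$.
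\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge2$. The first question of higher rank Brill--Noether theory is how large the ratio
\[
\lambda(E)\coloneqq h^0(E)/\rk E
\]
can be for a semistable bundle $E$ of slope $\mu(E)$. Feyzbakhsh and Novik \cite{FN} encode the answer in the \emph{Brill--Noether function} $\Phi_C$, the least upper semicontinuous function with $\lambda(E)\le\Phi_C(\mu(E))$ for all semistable $E$. They show that
\[
U_C\coloneqq\{(b,w)\in\R^2 : w>\Phi_C(b)\}
\]
is the quotient by $\GL$ of an open subset of the stability manifold of $\cD(\T)$, the derived category of coherent systems on $C$. Wall-crossing in this region needs upper bounds for $\Phi_C$ as an input, see \cite{FNO}.

The difficulty is that $\Phi_C$ involves all ranks at once. For a very general curve, the best bound we are aware of in the middle range of slopes comes from specialising to a curve on a K3 surface, where Feyzbakhsh and Li \cite{FL} proved
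\begin{equation}\label{eq.FL}
\Phi_C(b)\le 1+\frac1g+\frac{g\,b^2}{4(g-1)^2}\qquad(0\le b\le g-1).
\end{equation}
On K3 curves this is essentially attained, and it is linear in $g$ when $b$ is proportional to $g$. The dimension count suggests something much smaller for a general curve, namely the positive root $w$ of
\begin{equation}\label{eq.BN}
w\,(w-b+g-1)=g-1 .
\end{equation}
This root is about $1+(b-1)/g$ for $b=o(g)$, about $1/(1-t)$ for $b=tg$ with $t<1$ fixed, and about $\sqrt g$ for $b=g-1$. In this paper we improve the order of magnitude of \eqref{eq.FL} in each of these three ranges. In place of a K3 curve, we specialise to a random hyperbolic surface.

\medskip\noindent
$\bullet$ \textbf{(All slopes)}
Clifford's theorem bounds the arithmetic mean of $h^0(E)$ and $h^1(E)$, and \eqref{eq.BN} concerns their geometric mean. Between these two lies the \emph{logarithmic mean}
\[
\Lambda(x,y)\coloneqq\int_0^1x^\theta y^{1-\theta}\,d\theta ,
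\]
which equals $(x-y)/(\log x-\log y)$ for distinct $x,y>0$. Our main result is the following.

\begin{Thm}[= Theorem~\ref{thm-log}]\label{thm-log-intro}
There is an absolute constant $g_0$ such that, on a very general curve $C$ of genus $g\ge g_0$, every semistable bundle $E$ satisfies
\[
\Lambda\bigl(h^0(E),h^1(E)\bigr)\ \le\ \rk E\cdot\frac{g-1}{\log g-3}.
\]
In particular, $\Phi_C(g-1)\le (g-1)/(\log g-3)$, and $\Phi_C(t(g-1))\le 2e^3g^{t}$ for $0\le t\le1$.
\end{Thm}

The first inequality is asymptotically sharp, because $E=\cO$ gives $\Lambda(1,g)=(g-1)/\log g$.

\medskip\noindent
$\bullet$ \textbf{(Slopes below $g/2$)}
It is convenient to use the non-decreasing function
\[
\Psi_C(b)\coloneqq\sup\{\lambda(E): E\text{ semistable},\ \mu(E)\le b\}.
\]
On any open interval, a continuous upper bound for $\Psi_C$ is also one for $\Phi_C$.

\begin{Thm}[= Theorem~\ref{thm-half}]\label{thm-half-intro}
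Fix $0<\delta<\frac12$. If $g$ is large enough and $C$ is very general of genus $g$, then
\[
\Psi_C\bigl(t(g-1)\bigr)\le 1+12\,(2/\delta)^{1/\delta}\,t\qquad\text{for }0\le t\le\tfrac12-\delta .
\]
\end{Thm}

So, almost up to the gonality, $\lambda(E)$ is bounded independently of the rank and of the genus.

\medskip\noindent
$\bullet$ \textbf{(Small slopes)}
Applying Theorem~\ref{thm-log-intro} to dual span bundles gives matching upper and lower bounds.

\begin{Thm}[= Theorem~\ref{thm-small}]\label{thm-small-intro}
Fix $0<\delta<\varepsilon<1$. If $g$ is large enough and $C$ is very general of genus $g$, then
\[
\frac{b-1}{g+b-1}\ \le\ \Psi_C(b)-1\ \le\ \frac{b-1}{(1-\varepsilon)g}\qquad\text{for }1\le b\le g^{\delta}.
\]
\end{Thm}

Thus $\Psi_C(b)=1+(1+o(1))(b-1)/g$ for $1\le b\le g^{o(1)}$, exactly as \eqref{eq.BN} predicts.

These results determine the large genus shape of the region $U_C$. Write $\sigma_{b,w}$ for the stability condition attached in \cite{FN} to $(b,w)\in U_C$. For $X>1$, set
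\begin{equation}\label{eq.F}
I(X,t)\coloneqq\int_1^Xu^{-t}\,du,\qquad F_X(b)\coloneqq\frac{g-1}{I\bigl(X,\,b/(g-1)\bigr)} .
\end{equation}

\begin{Cor}[see Corollary~\ref{cor-stab}]\label{cor-stab-intro}
Let $C$ be very general of genus $g\ge g_0$, and put $X=g/e^3$. The region $\{w>F_X(b)\}$ is a convex subset of $U_C$. An object of class $(r,d,n)$ with $r\ne0$ which is $\sigma_{b,w}$-semistable at a point of this region satisfies $n/r\le F_X(d/r)$. As $g\to\infty$, the rescaled regions $g^{-1}U_C$ converge to $\{w>\max(0,b-1)\}$.
\end{Cor}

We do not determine the order of growth of $\Phi_C(g-1)$. Line bundles give the lower bound $\lfloor\sqrt g\rfloor$, and the gap between this and $g/\log g$ remains. Our thresholds on $g$ are not explicit, but none of them depends on the rank.

\subsection{Foundational and related works}
Clifford's theorem for semistable bundles appears in \cite{BGN} and was refined by Re \cite{Re} and Mercat \cite{Mer02}. The possible numbers of sections are known for slopes at most $2$ \cite{BGN,Mer99,Mer01}, and Theorem~\ref{thm-small-intro} extends these results asymptotically to unbounded slopes. In rank two, Bakker and Farkas proved Mercat's conjecture for general curves \cite{BF}. See \cite{New} for a survey, and \cite{Vil} for a study of $\Phi_C$ in genus four. The value $\Phi_C(g-1)$ is the invariant $\mathrm{BN}_C$ of \cite{FKLR}.

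Our analytic tools come from other subjects. Bounding a multiplicity by the Hilbert--Schmidt norm of a truncated kernel is the method of DeGeorge--Wallach \cite{DW} and Sarnak--Xue \cite{SX}. The exponent in $g^t$ is that of the Sarnak--Xue density hypothesis, and a logarithmic saving at $t=1$ is familiar from modular forms of weight one. Monk and Stan \cite{MS} applied the trace formula to Dirac operators on random surfaces. What we use here is that, after the Narasimhan--Seshadri theorem, one scalar kernel controls all semistable bundles of a given slope. We estimate that kernel with the count of closed geodesics due to Lipnowski and Wright \cite{LW}.

For $t<\frac14$, the inequality behind Theorem~\ref{thm-half-intro} has an infinitesimal form, which is a version of the eigenvalue bound of Arezzo--Ghigi--Loi \cite{AGL}. That bound builds on \cite{YY,BLY}. Expanding products of holomorphic sections in Laplace eigenfunctions is also the basis of the hyperbolic bootstrap \cite{KMP,Bon,GPSX}. To approach $t=\frac12$ we need surfaces with spectral gap close to $\frac14$. These were first constructed by Hide and Magee \cite{HM}, and they exist in every large genus by \cite{AM,HMT}. The proof of Lemma~\ref{lem-dual} uses a construction of Butler \cite{But}.

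\subsection{Organization of the paper}
Section~\ref{sec-prelim} contains the specialisation argument and a mean value inequality for sections. Theorems~\ref{thm-log-intro}, \ref{thm-half-intro} and \ref{thm-small-intro} are proved in Sections~\ref{sec-log}, \ref{sec-half} and \ref{sec-small} respectively. Section~\ref{sec-stab} gives the consequences for coherent systems. The appendix treats some explicit curves defined over number fields.

\section{Semistable bundles on hyperbolic surfaces}\label{sec-prelim}

In this section we collect three facts used throughout. Since $h^0$ is subadditive, a bound on $\lambda$ for stable bundles of a given slope also holds for semistable bundles of that slope. For the same reason, $\lambda(E)\le\Psi_C(b)$ whenever all Harder--Narasimhan slopes of $E$ are at most $b$.

\subsection{Very general curves}
Let $\cM_g(r,d,n)\subset\cM_g$ be the set of curves carrying a semistable bundle of rank $r$ and degree $d$ with $h^0\ge n$.

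\begin{Lem}\label{lem-closed}
The set $\cM_g(r,d,n)$ is Zariski closed.
\end{Lem}

\begin{proof}
Take a smooth family of curves over a base $S$ which is finite and surjective over $\cM_g$. By \cite[Theorem~1.21]{Sim}, the relative moduli space of semistable bundles of rank $r$ and degree $d$ is projective over $S$, and it is a good quotient of an open subscheme of a relative Quot scheme. In that open subscheme, the condition $h^0\ge n$ is closed and invariant. Its image is therefore closed in the quotient, hence in $S$ and in $\cM_g$.
\end{proof}

We call $C$ \emph{very general} if it avoids each of the countably many sets $\cM_g(r,d,n)$ that differ from $\cM_g$. Then any bound on $\lambda$ for semistable bundles of a given slope which holds on \emph{some} curve of genus $g$ also holds on $C$.

\subsection{The function $F_X$}
Recall the definition \eqref{eq.F}.

\begin{Lem}\label{lem-F}
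Let $X>1$.
\begin{enumerate}
\item The function $F_X$ is increasing and convex. It satisfies $F_X(b)-F_X(2g-2-b)=b-g+1$ and
\[
0<F_X(b)-\max(0,b-g+1)\le\frac{g-1}{\log X}.
\]
\item For $w\ge\max(0,b-g+1)$, we have $w\le F_X(b)$ if and only if
\[
\Lambda(w,\,w-b+g-1)\le\frac{g-1}{\log X}.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Put $B(z)=z/(e^z-1)$ and $z=\bigl(1-\frac b{g-1}\bigr)\log X$, so that $F_X(b)=\frac{g-1}{\log X}B(z)$. The function $B$ is positive, decreasing and convex, with $B(0)=1$ and
\[
B(-z)=B(z)+z=e^zB(z).
\]
This gives (a). It also gives $\Lambda(B(z),B(-z))=1$, so equality holds in (b) for $w=F_X(b)$. As $\Lambda(w,w-b+g-1)$ is strictly increasing in $w$, part (b) follows.
\end{proof}

\subsection{A mean value inequality}
Give the unit disc $\D$ its metric of curvature $-1$, and write $C=\Gamma\backslash\D$. The area of $C$ is $|C|=4\pi(g-1)$. For $z,z'\in\D$ at distance $R$, set $u(z,z')=\cosh^2(R/2)$. Then $u(0,z)=(1-|z|^2)^{-1}$, and in the coordinates $u=u(0,z)$, $\theta=\arg z$ the area form is $dA=2\,du\,d\theta$.

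For $x\in C$, choose a holomorphic covering map $\pi_x\colon\D\to C$ with $\pi_x(0)=x$. For a function $f$ on $C$, let $(M_Rf)(x)$ be the mean of $f\circ\pi_x$ over the circle of hyperbolic radius $R$ about $0$.

Let $E$ be a stable bundle of slope $t(g-1)$. By the Narasimhan--Seshadri theorem \cite{NS,Don}, $E$ has a Hermitian metric whose Chern curvature satisfies $i\Theta=\frac t2\,dA\cdot\mathrm{id}_E$. We always use this metric, and the associated $L^2$ inner product on $H^0(E)$.

\begin{Lem}\label{lem-mean}
Let $W$ be a finite-dimensional Hermitian vector space and let $s\in H^0(E\otimes W)$. For $p\in\{1,2\}$, $R>0$ and $x\in C$, we have
\[
\bigl(M_R|s|^p\bigr)(x)\ \ge\ \cosh(R/2)^{-pt}\,|s(x)|^p .
\]
\end{Lem}

\begin{proof}
We have $-i\partial\bar\partial\log(1-|z|^2)^t=\frac t2\,dA$. So the metric on $\pi_x^*E$ becomes flat after multiplication by $(1-|z|^2)^{-t}$. A parallel orthonormal frame for this flat metric is holomorphic. In such a frame, $\pi_x^*s$ is a holomorphic map $f\colon\D\to\C^{\rk E}\otimes W$, and
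\[
|s(\pi_x(z))|=(1-|z|^2)^{t/2}\,|f(z)| .
\]
The claim follows because $|f|^p$ is subharmonic.
\end{proof}

\section{The logarithmic Clifford theorem}\label{sec-log}

The goal of this section is the following statement.

\begin{Thm}\label{thm-log}
There is an absolute constant $g_0>e^3$ such that $\Phi_C\le F_{g/e^3}$ for every very general curve $C$ of genus $g\ge g_0$.
\end{Thm}

By Riemann--Roch and Lemma~\ref{lem-F}(b), this gives the first inequality of Theorem~\ref{thm-log-intro}. The other two follow from $I(X,1)=\log X$ and from $I(X,t)\ge\frac12X^{1-t}$, which holds for $X\ge2$ and $t\ge0$.

Fix $t\in[0,1]$ and $Y>1$, and write $I=I(Y,t)$. Define
\[
k(u)\coloneqq\begin{cases}u^{-t/2}&\text{if }u\le Y,\\ 0&\text{if }u>Y,\end{cases}
\qquad
K(z,z')\coloneqq\sum_{\gamma\in\Gamma}k\bigl(u(z,\gamma z')\bigr).
\]
Then $K$ is a bounded non-negative function on $C\times C$. We first bound $\lambda(E)$ by the norm of $K$. We then express this norm through closed geodesics, and finally choose a curve on which there are few of them.

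\begin{Prop}\label{prop-kernel}
On any curve $C$ of genus $g\ge 2$, a semistable bundle $E$ of slope $t(g-1)$ satisfies
\[
\lambda(E)\le\frac{\|K\|^2_{L^2(C\times C)}}{(4\pi I)^2}.
\]
\end{Prop}

\begin{proof}
We may assume that $E$ is stable. Let $s\in H^0(E)$. Unfolding to $\D$ and applying Lemma~\ref{lem-mean} with $p=1$ gives
\[
\int_CK(x,y)\,|s(y)|\,dA(y)\ \ge\ 4\pi\int_1^Yu^{-t/2}\cdot u^{-t/2}|s(x)|\,du\ =\ 4\pi I\,|s(x)| .
\]
By Cauchy--Schwarz, the evaluation map $\mathrm{ev}_x\colon H^0(E)\to E_x$ has operator norm at most $\|K(x,\cdot)\|_{L^2(C)}/(4\pi I)$. Its rank is at most $\rk E$. Hence, for an orthonormal basis $s_1,\dots,s_n$ of $H^0(E)$,
\[
\sum_i|s_i(x)|^2=\operatorname{tr}(\mathrm{ev}_x^*\mathrm{ev}_x)\le\rk E\cdot\frac{\|K(x,\cdot)\|^2_{L^2(C)}}{(4\pi I)^2}.
\]
Integrating over $x$ proves the claim.
\end{proof}

Let
\[
a(v)\coloneqq2\int_\R k\bigl(\cosh^2(v/2)+\xi^2\bigr)\,d\xi
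\]
be the Abel transform of $k$. Let $G\coloneqq a*a$ be its convolution square on $\R$, and set
\[
H(\ell)\coloneqq\sum_{j\ge1}\frac{\ell\,G(j\ell)}{2\sinh(j\ell/2)}\qquad(\ell>0).
\]
We write $\mathcal P(C)$ for the set of oriented primitive closed geodesics of $C$, and $\ell_\gamma$ for the length of $\gamma\in\mathcal P(C)$.

\begin{Lem}\label{lem-unfold}
We have
\[
\|K\|^2_{L^2(C\times C)}=16\pi^2(g-1)\,I+\sum_{\gamma\in\mathcal P(C)}H(\ell_\gamma).
\]
\end{Lem}

\begin{proof}
This is the geometric side of the Selberg trace formula \cite[Chapter~9]{Bus}. All terms are non-negative, so no smoothness of $k$ is needed. We recall the computation to fix the constants.

The integral $\int_\D k(u(z,\zeta))\,k(u(\zeta,z'))\,dA(\zeta)$ has the form $q(u(z,z'))$. Its Abel transform is $G$, because this transform takes composition of kernels to convolution. Unfolding gives
\[
\|K\|^2_{L^2(C\times C)}=\int_{\Gamma\backslash\D}\ \sum_{\gamma\in\Gamma}q\bigl(u(z,\gamma z)\bigr)\,dA(z).
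\]
The identity contributes $|C|\,q(1)=4\pi(g-1)\cdot4\pi I$.

The other conjugacy classes are the classes of $\gamma^j$, with $\gamma\in\mathcal P(C)$ and $j\ge1$. Each contributes an integral over the cylinder $\langle\gamma\rangle\backslash\D$. Put $\ell=\ell_\gamma$. At signed distance $\rho$ from the axis of $\gamma$, we have
\[
u(z,\gamma^jz)=\cosh^2(j\ell/2)+\sinh^2(j\ell/2)\sinh^2\rho .
\]
The area form of the cylinder pushes forward to $\ell\cosh\rho\,d\rho$. Substituting $\xi=\sinh(j\ell/2)\sinh\rho$ shows that the contribution is $\ell\,G(j\ell)/(2\sinh(j\ell/2))$.
\end{proof}

We use the following result of Lipnowski and Wright, in the case $D=2$, $\kappa=\frac12$ of their statement. For a measurable function $f\ge0$, put
\[
\mathcal I(f)\coloneqq\int_0^\infty f(\ell)\,\frac{4\sinh^2(\ell/2)}{\ell}\,d\ell,
\qquad
\widetilde f(\ell)\coloneqq\sup_{[\ell-1,\ell+1]}f .
\]

\begin{Thm}[{\cite[Theorem~1.3]{LW}}]\label{thm-LW}
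There are subsets $\cM_g'\subset\cM_g$, of Weil--Petersson probability tending to $1$, with the following properties. Every $C\in\cM'_g$ has systole at least $1/\log g$. For every $f\ge0$ supported in $[0,2\log g]$, the average of $\sum_{\gamma\in\mathcal P(C)}f(\ell_\gamma)$ over $\cM'_g$ is at most
\[
\mathcal I(f)+O\bigl(g^{-1/2}\,\mathcal I(\widetilde f)\bigr),
\]
with an implied constant independent of $f$ and $g$.
\end{Thm}

\begin{Lem}\label{lem-good}
Let $Y=(g-1)/5$. If $g$ exceeds an absolute constant, then for every $t\in[0,1]$ there is a curve $C$ of genus $g$ with
\[
\sum_{\gamma\in\mathcal P(C)}H(\ell_\gamma)\le80\pi^2\,Y^{2-t}.
\]
\end{Lem}

\begin{proof}
All implied constants below are absolute. The function $a$ is supported in $|v|\le\log(4Y)\le\log g$, and
\[
0\le a(v)\le4\,Y^{(1-t)/2}\int_0^{\sqrt Y}\frac{d\xi}{\sqrt{1+\xi^2}}=O\bigl(Y^{(1-t)/2}\log g\bigr).
\]
So $G$ is supported in $|v|\le2\log g$, and $0\le G=O(Y^{1-t}\log^3g)$. Computing $\int_\D k\,dA$ in horocyclic coordinates gives
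\[
\int_\R a(v)e^{v/2}\,dv=\int_\D k(u(0,z))\,dA(z)=4\pi\int_1^Yu^{-t/2}\,du\le8\pi\,Y^{1-t/2}.
\]
Therefore
\begin{equation}\label{eq.G}
\int_\R G(v)e^{v/2}\,dv\le64\pi^2\,Y^{2-t}.
\end{equation}

Let $f$ be equal to $H$ on $[1/\log g,\,2\log g]$ and zero elsewhere. For $C\in\cM'_g$, we have $f(\ell_\gamma)=H(\ell_\gamma)$ for all $\gamma\in\mathcal P(C)$. Write $f=f_1+f_2$, where $f_1$ comes from the term $j=1$. By \eqref{eq.G},
\[
\mathcal I(f_1)\le\int_0^\infty2\sinh(\ell/2)\,G(\ell)\,d\ell\le64\pi^2\,Y^{2-t}.
\]
For $j\ge2$ we have $\sinh(j\ell/2)\ge e^{(j-2)\ell/2}\sinh\ell$. For $\ell\ge1/\log g$ we have $\sum_{j\ge2}e^{-(j-2)\ell/2}=O(\log g)$. Hence
\[
f_2(\ell)=O\Bigl(Y^{1-t}\log^4g\cdot\frac{\ell}{\sinh\ell}\Bigr),
\qquad
\mathcal I(f_2)=O\bigl(Y^{1-t}\log^5g\bigr).
\]
The same estimates give $\widetilde f(\ell)=O(Y^{1-t}e^{-\ell/2}\log^5g)$, and $\widetilde f$ vanishes for $\ell>2\log g+1$. Since $4\sinh^2(\ell/2)/\ell\le e^\ell$, we obtain
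\[
\mathcal I(\widetilde f)=O\bigl(g\,Y^{1-t}\log^5g\bigr).
\]
By Theorem~\ref{thm-LW}, the average of $\sum_\gamma H(\ell_\gamma)$ over $\cM'_g$ is at most
\[
\bigl(64\pi^2+O(g^{-1/2}\log^5g)\bigr)\,Y^{2-t}.
\]
For large $g$, some curve in $\cM'_g$ therefore satisfies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-log}]
Let $Y=(g-1)/5$ and $X=g/e^3$. Take $g$ so large that Lemma~\ref{lem-good} applies and $Y/e\ge X\ge2$. Fix $t\in[0,1]$, and let $E$ be a semistable bundle of slope $t(g-1)$ on the curve given by Lemma~\ref{lem-good}. By Proposition~\ref{prop-kernel} and Lemma~\ref{lem-unfold},
\[
\lambda(E)\le\frac{g-1}{I}+\frac{5\,Y^{2-t}}{I^2}=(g-1)\Bigl(\frac1I+\frac{Y^{1-t}}{I^2}\Bigr).
\]
Consider $\beta(v)=1/I(e^v,t)$ for $v>0$. It equals $(1-t)/(e^{(1-t)v}-1)$ if $t<1$, and $1/v$ if $t=1$, so it is convex. Its derivative at $\log Y$ is $-Y^{1-t}/I^2$. Comparing $\beta$ with its tangent line gives
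\[
\frac1I+\frac{Y^{1-t}}{I^2}\le\beta(\log Y-1)\le\frac1{I(X,t)} .
\]
Thus $\lambda(E)\le F_X(\mu(E))$.

By Lemma~\ref{lem-closed}, this inequality holds on a very general curve for all semistable bundles with slope in $[0,g-1]$. It is trivial for negative slopes. It follows for slopes above $g-1$ from Serre duality and Lemma~\ref{lem-F}(a). Since $F_X$ is continuous, we conclude that $\Phi_C\le F_X$.
\end{proof}

\section{Slopes below half the genus}\label{sec-half}

In this section we use the spectral gap in place of the length spectrum, and prove the following.

\begin{Thm}\label{thm-half}
Fix $0<\delta<\frac12$. If $g$ is large enough and $C$ is very general of genus $g$, then $\Psi_C(t(g-1))\le1+12\,(2/\delta)^{1/\delta}\,t$ for $0\le t\le\frac12-\delta$.
\end{Thm}

Let $\gap(C)$ be the first positive eigenvalue of the hyperbolic Laplacian of $C$. The operator $M_R$ acts on an eigenfunction with eigenvalue $\frac14-\nu^2$, where $\nu\in[0,\frac12]\cup i\R$, by the spherical function
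\begin{equation}\label{eq.phi}
\varphi_\nu(R)=P_{\nu-1/2}(\cosh R)=\frac{\sqrt2}{\pi}\int_0^R\frac{\cosh(\nu v)}{\sqrt{\cosh R-\cosh v}}\,dv .
\end{equation}
Suppose that $\gap(C)\ge\frac14-\nu^2$ with $0\le\nu<\frac12$. Then \eqref{eq.phi} shows that
\begin{equation}\label{eq.gap}
\langle M_Rf,f\rangle\le\varphi_\nu(R)\,\|f\|^2\qquad\text{whenever }\int_Cf\,dA=0 .
\end{equation}

\begin{Prop}\label{prop-gap}
Suppose that $\gap(C)\ge\frac14-\nu^2$ with $0\le\nu<\frac12$. Let $t\ge0$ and $R>0$ satisfy $\cosh(R/2)^{-2t}>\varphi_\nu(R)$. Then
\[
\Psi_C\bigl(t(g-1)\bigr)\le\frac{1-\varphi_\nu(R)}{\cosh(R/2)^{-2t}-\varphi_\nu(R)} .
\]
\end{Prop}

\begin{proof}
The right-hand side increases with $t$, so it suffices to bound $\lambda(E)$ for a stable bundle $E$ of slope exactly $t(g-1)$. Let $r=\rk E$, and let $s_1,\dots,s_n$ be an orthonormal basis of $H^0(E)$. Put
\[
f_{ij}(x)=\langle s_i(x),s_j(x)\rangle,\qquad N=\sum_{i,j}\|f_{ij}\|^2_{L^2(C)} .
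\]
The matrix $(f_{ij}(x))$ is positive semidefinite of rank at most $r$, and its trace has integral $n$. Two applications of Cauchy--Schwarz give
\begin{equation}\label{eq.N}
N\ge\frac1r\int_C\Bigl(\sum_if_{ii}\Bigr)^2dA\ge\frac{n^2}{r\,|C|}.
\end{equation}

For fixed $x\in C$, consider the holomorphic section $\tau_x=\sum_is_i\otimes\overline{s_i(x)}$ of $E\otimes\overline{E_x}$. It satisfies
\[
|\tau_x(y)|^2=\sum_{i,j}f_{ij}(y)\,\overline{f_{ij}(x)} .
\]
Apply Lemma~\ref{lem-mean} with $p=2$ to $\tau_x$ at the point $x$, and integrate over $x$. This gives
\[
\sum_{i,j}\langle M_Rf_{ij},f_{ij}\rangle\ge\cosh(R/2)^{-2t}\,N .
\]
On the other hand, $\int_Cf_{ij}\,dA$ equals $1$ if $i=j$ and $0$ otherwise. So the projections of the $f_{ij}$ onto the constants have total squared norm $n/|C|$. By \eqref{eq.gap},
\[
\sum_{i,j}\langle M_Rf_{ij},f_{ij}\rangle\le\frac n{|C|}+\varphi_\nu(R)\Bigl(N-\frac n{|C|}\Bigr).
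\]
Hence $\bigl(\cosh(R/2)^{-2t}-\varphi_\nu(R)\bigr)N\le(1-\varphi_\nu(R))\,n/|C|$, and \eqref{eq.N} completes the proof.
\end{proof}

Letting $R\to0$ gives the infinitesimal form mentioned in the Introduction; compare \cite{AGL}.

\begin{Cor}\label{cor-linear}
If $g$ is large enough and $C$ is very general, then $\Psi_C(t(g-1))\le1+12t$ for $0\le t\le\frac1{12}$.
\end{Cor}

\begin{proof}
By \cite[Theorem~1.1]{LW}, for every $\varepsilon>0$ the Weil--Petersson probability that $\gap(C)\ge\frac3{16}-\varepsilon$ tends to $1$. By Lemma~\ref{lem-closed}, we may therefore replace $C$ with a curve whose gap is at least $\frac16$. Choose $\nu$ with $\frac14-\nu^2=\frac16$. As $R\to0$,
\[
\varphi_\nu(R)=1-\tfrac1{24}R^2+O(R^4),\qquad\cosh(R/2)^{-2t}=1-\tfrac t4R^2+O(R^4).
\]
So Proposition~\ref{prop-gap} gives $\Psi_C(t(g-1))\le1/(1-6t)\le1+12t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-half}]
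We have $\cosh R-\cosh v=\frac12e^R(1-e^{-R-v})(1-e^{v-R})$ and $\int_0^R(1-e^{-v})^{-1/2}dv\le R+\log4$. So \eqref{eq.phi} gives
\[
\varphi_0(R)\le\frac2\pi\cdot\frac{R+\log4}{\sqrt{1-e^{-R}}}\;e^{-R/2}<R\,e^{-R/2}\qquad\text{for }R\ge4 .
\]
Take $R=\frac2\delta\log\frac2\delta>4$. By continuity, there is $\nu\in(0,\frac12)$, depending only on $\delta$, with $\varphi_\nu(R)\le Re^{-R/2}$.

By \cite{AM}, or \cite[Theorem~1.1]{HMT}, the Weil--Petersson probability that $\gap(C)\ge\frac14-\nu^2$ tends to $1$ as $g\to\infty$. Hence, for large $g$, the bound of Proposition~\ref{prop-gap} with this $\nu$ holds on some curve, and so on a very general one.

For $t\le\frac12-\delta$, we have $\cosh(R/2)^{-2t}\ge e^{-tR}\ge e^{\delta R}e^{-R/2}$. Moreover,
\[
e^{\delta R}-R\ge\frac4{\delta^2}\Bigl(1-\frac1e\Bigr)>1 .
\]
Therefore $\Psi_C(t(g-1))\le e^{R/2}=(2/\delta)^{1/\delta}$. This proves the claim for $t\ge\frac1{12}$, and Corollary~\ref{cor-linear} proves it for $t\le\frac1{12}$.
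\end{proof}

\section{Dual spans and small slopes}\label{sec-small}

In this section we determine $\Psi_C$ asymptotically for small slopes.

\begin{Thm}\label{thm-small}
Fix $0<\delta<\varepsilon<1$. If $g$ is large enough and $C$ is very general of genus $g$, then
\[
\frac{b-1}{g+b-1}\le\Psi_C(b)-1\le\frac{b-1}{(1-\varepsilon)g}\qquad\text{for }1\le b\le g^\delta .
\]
\end{Thm}

If $\lambda(E)$ is slightly larger than $1$, then the dual span of $E$ has many sections compared with its rank, and Theorem~\ref{thm-log} is very precise for such bundles. The dual span need not be semistable, and the next lemma deals with this.

\begin{Lem}\label{lem-dual}
Let $E$ be a semistable bundle on any curve $C$, with $\mu(E)\le b$ and $\lambda(E)>1$. Then there is a number $m$ with $\lambda(E)\le m\le\Psi_C(b)$ such that
\[
\Psi_C\Bigl(\frac b{m-1}\Bigr)\ge\frac m{m-1}.
\]
If $E$ is a line bundle, one can take $m=h^0(E)$.
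\end{Lem}

\begin{proof}
For a non-zero subspace $V\subset H^0(E)$, let $E_V\subset E$ be the subsheaf it generates. Choose $V$ to maximise $m=\dim V/\rk E_V$. Then $m\ge\lambda(E)$, with equality if $E$ is a line bundle. All Harder--Narasimhan slopes of $E_V$ are at most $b$, so $m\le\Psi_C(b)$.

The bundle $M=\ker(\cO\otimes V\to E_V)$ has rank $(m-1)\rk E_V>0$, and $\mu(M^\vee)\le b/(m-1)$. Let $M_1\subset M$ be the first step of its Harder--Narasimhan filtration. Then $M_1^\vee$ is semistable of slope at most $b/(m-1)$.

Let $W\subset V$ be the smallest subspace with $M_1\subset\cO\otimes W$. By minimality, $W^\vee\to H^0(M_1^\vee)$ is injective. Since $M_1$ lies in the kernel of $\cO\otimes W\to E_W$, the maximality of $m$ gives
\[
\rk M_1\le\dim W-\rk E_W\le\Bigl(1-\frac1m\Bigr)\dim W .
\]
Hence $\lambda(M_1^\vee)\ge m/(m-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-small}]
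We start with the lower bound, which is clear for $b=1$. For $n\ge1$, a general line bundle of degree $g+n$ has $n+1$ sections. So Lemma~\ref{lem-dual} gives $\Psi_C(1+g/n)\ge1+1/n$. For $b>1$, take $n=\lceil g/(b-1)\rceil\le(g+b-1)/(b-1)$.

For the upper bound, suppose that $E$ is semistable with $\mu(E)\le b$ and
\[
\lambda(E)>1+\frac{b-1}{(1-\varepsilon)g}.
\]
Take $m$ as in Lemma~\ref{lem-dual}, and put $y=g(m-1)>0$ and $\eta=y-(b-1)$. Our assumption gives $\eta>\varepsilon y$. Since $m\le\Psi_C(b)$, Corollary~\ref{cor-linear} gives $y\le13g^\delta$ for large $g$.

Set $b'=b/(m-1)$ and $w=m/(m-1)$. Then
\[
w-b'+g-1=\frac\eta{m-1}>0 .
\]
As $F_{g/e^3}$ is increasing, Lemma~\ref{lem-dual} and Theorem~\ref{thm-log} give $w\le\Psi_C(b')\le F_{g/e^3}(b')$. By Lemma~\ref{lem-F}(b) and the homogeneity of $\Lambda$,
\[
\Lambda(m,\eta)\le\frac{(m-1)(g-1)}{\log g-3}\le\frac y{\log g-3}.
\]
We divide by $y$ and use the monotonicity of $\Lambda$ to obtain
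\[
\Lambda\Bigl(\frac1{13g^\delta},\,\varepsilon\Bigr)\le\Lambda\Bigl(\frac my,\frac\eta y\Bigr)\le\frac1{\log g-3}.
\]
The left-hand side equals $(\varepsilon/\delta+o(1))/\log g$. Since $\varepsilon>\delta$, this is impossible once $g$ is large in terms of $\varepsilon$ and $\delta$.
\end{proof}

\section{Stability conditions on coherent systems}\label{sec-stab}

We now return to $\cD(\T)$. The class of a coherent system $T=[\cO\otimes V\to E]$ is $(r,d,n)=(\rk E,\deg E,\dim V)$. For $\alpha>0$ and $r>0$, its $\alpha$-slope is $\mu_\alpha(T)=(d+\alpha n)/r$.

We need two results from \cite{FN}. By \cite[Theorem~3.3]{FN}, every $(b,w)\in U_C$ defines a stability condition $\sigma_{b,w}$ on $\cD(\T)$. By \cite[Proposition~6.2]{FN}, if an object of class $(r,d,n)$ with $r\ne0$ is semistable at some point of an open convex subset $U\subset U_C$, then $(d/r,n/r)\notin U$.

\begin{Cor}\label{cor-stab}
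Let $C$ be very general of genus $g\ge g_0$, and put $X=g/e^3$.
\begin{enumerate}
\item For all $b\in\R$,
\[
0\le\Phi_C(b)-\max(0,b-g+1)\le\frac{g-1}{\log g-3}.
\]
So $g^{-1}U_C$ is at Hausdorff distance $O(1/\log g)$ from $\{w>\max(0,b-1)\}$.
\item The region $\{w>F_X(b)\}$ is an open convex subset of $U_C$. If an object of class $(r,d,n)$ with $r\ne0$ is $\sigma_{b,w}$-semistable at a point of this region, then $n/r\le F_X(d/r)$.
\item For any $\alpha>0$, a $\mu_\alpha$-semistable coherent system of class $(r,d,n)$ with $r>0$ satisfies $n/r\le\Psi_C(d/r)$. So it obeys the upper bounds of Theorems~\ref{thm-log}, \ref{thm-half} and~\ref{thm-small} in their respective ranges.
\end{enumerate}
\end{Cor}

\begin{proof}
The lower bound in (a) is Riemann--Roch, as stable bundles of every rational slope exist. The upper bound in (a) and the first claim of (b) follow from Theorem~\ref{thm-log} and Lemma~\ref{lem-F}(a). The second claim of (b) then follows from \cite[Proposition~6.2]{FN}.

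For (c), semistability implies that $E$ is a vector bundle and $V\subset H^0(E)$. Let $E''\ne0$ be the quotient of $E$ by the part of its Harder--Narasimhan filtration with slopes greater than $d/r$. Let $V''$ be the image of $V$ in $H^0(E'')$. The quotient $[\cO\otimes V''\to E'']$ of $T$ has $\alpha$-slope at least $\mu_\alpha(T)$, while $\mu(E'')\le d/r$. Hence
\[
\frac nr\le\frac{\dim V''}{\rk E''}\le\lambda(E'')\le\Psi_C(d/r).\qedhere
\]
\end{proof}

\section{Appendix: Arithmetic curves}

A statement about very general curves need not apply to any curve defined over $\overline{\mathbb Q}$. The following variant of Theorem~\ref{thm-log} does, and it does not use Theorem~\ref{thm-LW}.

\begin{Prop}\label{prop-sys}
Let $C$ be a curve of genus $g\ge2$ with hyperbolic systole $\ell$. Then $\Phi_C\le F_Y$ for $Y=\cosh^2(\ell/4)$.
\end{Prop}

\begin{proof}
For this $Y$, the bounded function $a$ is supported in $|v|\le\ell/2$. So $G$ vanishes for $|v|\ge\ell$, and the sum in Lemma~\ref{lem-unfold} is zero. Proposition~\ref{prop-kernel} gives $\lambda(E)\le F_Y(\mu(E))$ for semistable $E$ with slope in $[0,g-1]$. We conclude by Serre duality, as in the proof of Theorem~\ref{thm-log}.
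\end{proof}

Buser and Sarnak \cite{BS} gave a sequence of congruence covers of a compact Shimura curve with $g\to\infty$ and $\ell\ge\frac43\log g-O(1)$. These curves are defined over number fields. By Proposition~\ref{prop-sys} and Lemma~\ref{lem-F}(b), every semistable bundle $E$ on them satisfies
\[
\Lambda\bigl(h^0(E),h^1(E)\bigr)\le\Bigl(\frac32+o(1)\Bigr)\,\rk E\cdot\frac g{\log g}.
\]

\end{document}
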